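\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Kb}{\overline{\mathbb K}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sO}{\widetilde O}
\newcommand{\aO}{\widehat O_B}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Factoring bivariate polynomials over finite fields\\ in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
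We study the factorization into irreducibles of a polynomial of total degree $d$ in two variables over a finite field $\F_q$. Such a polynomial has about $d^2/2$ coefficients, whereas the best known algorithms have a worst-case cost that is cubic in $d$. We give a Las-Vegas algorithm of expected bit complexity
$O((d^2\log q+d^{4/3}\log^2q)^{1+\varepsilon})$, for any fixed $\varepsilon>0$. The bound holds for every input and in every characteristic. It lowers the exponent of $d$ from $3$, obtained by Lecerf, to $2+\varepsilon$, and it is almost linear in the input size as long as $\log q\leq d^{2/3}$. We deduce a Monte-Carlo test of absolute irreducibility for integer polynomials of degree $d$ and bitsize $\tau$ that runs in $O((d^2\tau)^{1+\varepsilon})$ bit operations.
\end{abstract}

\section{Introduction}\label{sec:intro}

The usual way of factoring a polynomial $F\in\F_q[x,y]$ is by \emph{lifting and recombination}. One factors $F(0,y)$, lifts its factors to $\F_q[[x]][y]$, and then determines which lifted factors belong to the same factor of $F$. If $F$ has total degree $d$, the first two stages take time essentially $d^2$, which is the size of the input. Recombination is the expensive stage, because there may be as many as $d$ lifted factors to sort out.

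Polynomial-time algorithms date back to the 1980s \cite{Len85,GK85}. Gao and Lauder \cite{GL02} showed that lifting and recombination takes almost linear time on average over the inputs, most of which are irreducible. For the worst case, Gao \cite{Gao03} reduced the problem, in large characteristic, to a linear partial differential equation. Belabas et al.\ \cite{BHKS09} turned recombination into a linear system by means of logarithmic derivatives. Bostan et al.\ \cite{BLSSW04} and Lecerf \cite{Lec06} then proved that a lifting precision linear in $d$ is enough in large characteristic.

This line of work led to the algorithms of Lecerf \cite{Lec10}, which cover all characteristics. Apart from univariate factorization, they use $\sO(d^{\omega+1})$ field operations deterministically and $\sO(d^3)$ with randomization. Here $\omega$ is the exponent of matrix multiplication and $\sO$ hides logarithmic factors. Ch\`eze and Lecerf \cite{CL07} obtained a cubic randomized bound for absolute factorization in zero or large characteristic. Better bounds are known for polynomials with a favorable Newton polygon or a favorable fiber \cite{Wei10,Wei17}. To our knowledge, the worst-case exponent has remained $3$, and the existence of an algorithm with almost linear cost has been open. Note that even $\omega=2$ would not bring the above bounds below $d^3$.

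In the meantime, the fast modular composition of Kedlaya and Umans \cite{KU11} has lowered the exponents of several elimination problems over finite fields; see van der Hoeven and Lecerf \cite{HL21} and Villard \cite{Vil23}. We rely on it as well. It does not, however, reduce the number of unknowns in the recombination problem.

\smallskip
\noindent{\bf Main results.}\quad
We prove that any polynomial of total degree $d$ in $\F_q[x,y]$ can be factored by a Las-Vegas algorithm with an expected number of
\[O\big((d^2\log q+d^{4/3}\log^2q)^{1+\varepsilon}\big)\]
bit operations (Theorem~\ref{thm:main}). The output is always correct, and the expectation is over the random choices of the algorithm only. The exponent of $d$ is optimal up to $\varepsilon$. The term in $\log^2q$ comes from univariate factorization.

As a consequence, absolute irreducibility can be tested with one-sided error in $O((d^2\log^2q)^{1+\varepsilon})$ bit operations over $\F_q$, and in $O((d^2\tau)^{1+\varepsilon})$ bit operations for integer coefficients of bitsize $\tau$ (Theorem~\ref{thm:abs}).

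\section{Overview}\label{sec:overview}

Our approach has some resemblance to the method of Bouzidi, Lazard, Moroz, Pouget and Rouillier \cite{BLMPR14} for computing separating linear forms. They pass between a curve and a zero-dimensional system. They replace one equation of the system by its square, which keeps the distinct solutions and raises their multiplicities, and they extract a count from the added multiplicities. This count then certifies their random choices, because an unlucky choice can move it in one direction only. Our algorithm has analogous steps for the number of irreducible factors. The count is obtained here by other means, and we use no theorem specific to \cite{BLMPR14}.

We cut the curve $F$ with a random curve $g$ of degree about $e$ rather than with a line. The system $\{F,g\}$ has about $de$ solutions. Although this is more than $d$, we show in Section~\ref{sec:system} that they form only $\sO(d/e)$ conjugacy classes over $\F_q$. Conjugate solutions lie on the same factor, so recombination has only $\sO(d/e)$ unknowns. This requires that $F$ has no factor of degree at most $e$, and such factors are removed beforehand in Section~\ref{sec:small}.

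In Section~\ref{sec:large}, we replace $g$ by a power $g^T$, with $T$ about $d/e$. The unknowns are unchanged, but the system now has about $d^2$ solutions counted with multiplicity. Residues at these solutions give a small linear system, and the dimension of its kernel is never less than the number of factors. To prove that equality is likely in every characteristic, we take for $g$ the product of two independent random polynomials. The first leaves few candidates for a spurious kernel vector, and the second rules them all out.

Up to factors $d^\varepsilon$, the small factors cost $de^3$, finding the conjugacy classes costs $(de)^{3/2}$, and Gaussian elimination costs $(d/e)^3$. All three equal $d^2$ for $e=d^{1/3}$. Section~\ref{sec:wrap} assembles the algorithm, and Section~\ref{sec:abs} treats absolute irreducibility.

\section{Notation and preliminaries}\label{sec:prelim}

Let $\K=\F_q$ have characteristic $p$ and be given as $\F_p[z]$ modulo an irreducible polynomial. Complexities refer to a random access machine, on which an operation in $\K$ costs $\sO(\log q)$ bit operations. We say that a task costs $\aO(f)$ if, for every fixed $\varepsilon>0$, it can be done with an expected number of $O(f^{1+\varepsilon})$ bit operations. Logarithms are in base 2.

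The degree of a bivariate polynomial is its total degree. We call $F\in\K[x,y]$ \emph{normalized} if it is monic in $y$, $\deg_yF=\deg F$, and $F(0,y)$ is squarefree. Such a polynomial is squarefree. Its factors, which we take monic in $y$, are normalized. Reduction modulo $F$ with respect to $y$ does not increase the degree.

\emph{Points} have coordinates in the algebraic closure $\Kb$. A \emph{closed point} of degree $k$ is a class of $k$ points conjugate over $\K$. We identify it with its maximal ideal $\mm\subset\K[x,y]$, which has codimension $k$. Let $P=(\alpha,\beta)$ be a point of $F$ where $F_y=\partial F/\partial y$ does not vanish. There is a unique $\phi_P\in\Kb[[x-\alpha]]$ with constant term $\beta$ such that $F(x,\phi_P)=0$. We write $\ord_PH$ for the valuation of $H(x,\phi_P)$. It is the intersection multiplicity of $F$ and $H$ at $P$. It extends to the fraction field of $\K[x,y]/(G)$, where $G$ is the irreducible factor of $F$ through $P$.

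For $\Theta\in\K(x)$, we denote by $\langle\Theta\rangle$ the sum of its residues at all finite poles. This is the coefficient of $x^{-1}$ in the expansion of $\Theta$ at infinity, so it vanishes when $\deg\Theta\leq-2$.

\smallskip
\noindent{\bf Plane curves.}\quad
We need B\'ezout's theorem, the Hilbert function of a complete intersection, and Weil's bound for possibly singular curves.

\begin{lemma}[see e.g.\ \cite{EGH96}]\label{lem:ci}
Let $G,H$ be coprime bivariate polynomials over a field, of degrees $s,t\geq1$. Let $A$ be the quotient of the polynomial ring by $(G,H)$, and let $A_j$ be the image in $A$ of the polynomials of degree at most $j$.
\begin{enumerate}
\item[(i)] $\dim A\leq st$, with equality if and only if $G$ and $H$ have no common zero at infinity.
\item[(ii)] $A_j=A$ for $j\geq s+t-2$.
\item[(iii)] If $\dim A=st$, then $\dim A_j=\#\{(u,v)\in\Z^2: 0\leq u<s,\ 0\leq v<t,\ u+v\leq j\}$.
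\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{AP96}]\label{lem:weil}
The number of $\F_Q$-points of an absolutely irreducible projective plane curve of degree $\delta$ over $\F_Q$ differs from $Q+1$ by at most $(\delta-1)(\delta-2)\sqrt Q$.
\end{lemma}

\noindent{\bf Complexity.}\quad
We freely use softly linear algorithms for products, divisions, univariate gcds, Taylor shifts, remainder trees and Chinese remaindering \cite{GG13}, as well as the following results.

\begin{lemma}[{\cite[\S7, \S8]{KU11}}]\label{lem:ku}
Let $S\in\K[x]$ be monic of degree $N$ and let $u,c\in\K[x]/(S)$.
\begin{enumerate}
\item[(i)] For $H\in\K[x,y]$ of degree $\delta$, computing $H(x,u)\bmod S$ costs $\aO((\delta^2+N)\log q)$. For univariate $H$ of degree less than $N$, computing $H(u)\bmod S$ costs $\aO(N\log q)$.
\item[(ii)] Computing $\langle cu^k/S\rangle$ for all $0\leq k<N$ costs $\aO(N\log q)$.
\item[(iii)] Factoring $S$ by a Las-Vegas algorithm costs $\aO(N^{3/2}\log q+N\log^2q)$.
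\end{enumerate}
\end{lemma}

Item (ii) is modular power projection for the linear form $f\mapsto\langle cf/S\rangle$. The values of this form on the monomials are read from the expansion of $c/S$ at infinity.

\begin{lemma}\label{lem:classical}
The following bounds count operations in $\K$.
\begin{enumerate}
\item[(i)] {\rm\cite[Ch.~15]{GG13}} Let $F$ be monic in $y$ and of degree at most $d$. A factorization of $F(0,y)$ into pairwise coprime monic factors lifts uniquely to monic factors in $\K[[x]][y]$. Computing them modulo $x^{d+1}$ takes $\sO(d^2)$ operations.
\item[(ii)] {\rm\cite[Ch.~11]{GG13}} The resultant, or any one subresultant, with respect to $y$ of two polynomials of degrees at most $d$ in $x$ and $E$ in $y$ takes $\sO(dE^2)$ operations.
\item[(iii)] {\rm\cite{JNSV16}} Let $C\in\K[x]^{l\times k}$ and $k\sigma\geq l$. Among the nonzero rows $(H_0,\dots,H_{l-1})$ over $\K[x]$ whose product with $C$ vanishes modulo $x^\sigma$, one that minimizes $\max_j(\deg H_j+j)$ can be found with $\sO(l^2k\sigma)$ operations.
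\end{enumerate}
\end{lemma}

In (iii), the row is taken from a shifted minimal approximant basis, computed with classical matrix multiplication.

\smallskip
\noindent{\bf Parameters.}\quad
Throughout Sections~\ref{sec:small}--\ref{sec:large}, $F$ is normalized of degree $n$ with $1\leq n\leq d$, and
\begin{equation}\label{eq:param}
q\geq p^2d^6,\quad e=\lceil d^{1/3}\log d\rceil,\quad E=2e,\quad B=\lceil d^{2/3}\log d\rceil,\quad T=10B,\quad m=ET.
\end{equation}
We assume that $d$ exceeds a large enough absolute constant $d_0$. In particular $4e^2<d$, $B\leq e^2/2$ and $d\leq EB\leq d^2/2$. Note that $m=\sO(d)$. A factor of $F$ is \emph{small} if it is irreducible of degree at most $e$. We set
\[\mathcal C=d^2\log q+d^{4/3}\log^2q.\]

\section{Small factors}\label{sec:small}

Algorithm~\ref{alg:small} recovers a factor from one of its lifted factors as a short vector of a polynomial lattice, following Lenstra \cite{Len85}. Doing this for every lifted factor would be too slow, so we sample them.

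\begin{algorithm}[ht]
\caption{Small factors}\label{alg:small}
\begin{algorithmic}[1]
\REQUIRE $F$ normalized of degree $d$
\ENSURE A set of irreducible factors of $F$
\STATE Factor $F(0,y)$ into irreducibles $f_i$, and lift them to factors $F_i$ of $F$ modulo $x^{d+1}$
\FOR{each $\delta\in\{1,2,4,\dots\}$ with $\delta<2e$}
\STATE Draw $\lceil4(d/\delta)\ln d\rceil$ independent indices, $i$ having probability $\deg f_i/d$
\FOR{each drawn $i$ such that $k=\deg f_i\leq\delta$}
\STATE With $\sigma=\lfloor\delta^2/k\rfloor+1$, find a nonzero $H$ of least degree in $L=\{H\in(F_i,x^\sigma):\deg_yH\leq\delta\}$\label{l:lattice}
\STATE If $\deg H=\deg_yH$, make $H$ monic in $y$ and keep it as a candidate
\ENDFOR
\ENDFOR
\RETURN the distinct candidates that divide $F$
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:small}
Algorithm~\ref{alg:small} costs $\aO(\mathcal C)$ and returns only irreducible factors of $F$. With probability at least $1-1/d$, these include all the small factors.
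\end{proposition}

\begin{proof}
We begin with correctness. Consider Line~\ref{l:lattice}, and let $G$ be the unique irreducible factor of $F$ such that $f_i$ divides $G(0,y)$. By uniqueness of the lifting, $G\in(F_i,x^\sigma)$. Suppose that $H$ divides $F$. Since $f_i$ divides $H(0,y)$, $G$ divides $H$. Hence $G\in L$, and $H=G$ by minimality.

Conversely, suppose that $\deg G\leq\delta$. Then $G\in L$ and $\deg H\leq\deg G$. The algebra $\K[x,y]/(G,H)$ maps onto $\K[x,y]/(F_i,x^\sigma)$, which has dimension $k\sigma>\delta^2$. By Lemma~\ref{lem:ci}(i), $G$ and $H$ are not coprime, so $H$ is proportional to $G$. Now every small factor $G$ satisfies $\delta/2<\deg G\leq\delta$ for one of the values of $\delta$. It is therefore missed with probability at most $(1-\frac{\delta}{2d})^{4(d/\delta)\ln d}\leq d^{-2}$, and there are at most $d$ factors.

We turn to the cost. The first line is covered by Lemmas~\ref{lem:ku}(iii) and~\ref{lem:classical}(i). In Line~\ref{l:lattice}, the matrix of the remainders of $1,y,\dots,y^\delta$ modulo $(F_i,x^\sigma)$ takes $\sO(\delta^3)$ operations, and Lemma~\ref{lem:classical}(iii) gives $H$ with $\sO(\delta^4)$ operations. The loops thus take $\sO(de^3)=\sO(d^2)$ operations. The degrees of the candidates add up to $\sO(d)$, and the remainder of $F$ by a candidate has degree at most $d$. One remainder tree over $\K[x]/(x^{d+1})$ therefore performs all the divisibility tests with $\sO(d^2)$ operations.
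\end{proof}

\section{From a curve to a system}\label{sec:system}

From now on, $g_1$ and $g_2$ are independent uniformly random polynomials of degree at most $e$ in $\K[x,y]$. We set $g=g_1g_2$ and $R=\Res_y(F,g)$, and we let $Z$ be the set of solutions of $\{F,g\}$. We show that $x$ is likely to separate $Z$, and that $Z$ is likely to consist of few closed points.

\subsection{Separating form}

\begin{definition}\label{def:adm}
The pair $(g_1,g_2)$ is {\bf admissible} if $\deg_yg=E$, $R$ is squarefree of degree $nE$, and $xF_y$ vanishes nowhere on $Z$.
\end{definition}

For an admissible pair, we scale $R$ to be monic. Above each of its $nE$ roots lies a point of $Z$. By B\'ezout's theorem there are no other solutions, even at infinity, and all solutions are simple. This has three consequences.
\begin{itemize}
\item The form $x$ separates $Z$, so the closed points of $Z$ correspond to the irreducible factors $R_1,\dots,R_r$ of $R$.
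\item $\ord_Pg=1$ for all $P\in Z$.
\item Each factor $G$ of $F$ meets each $g_j$ in exactly $e\deg G$ distinct points.
\end{itemize}

\begin{lemma}\label{lem:adm}
The pair $(g_1,g_2)$ is admissible with probability $1-O(d^{-3})$.
\end{lemma}

\begin{proof}
The polynomial $\Delta=\Res_y(F,F_y)$ is nonzero since $F(0,y)$ is squarefree. Let $X\subset\Kb$ be a finite set containing the roots of $x\Delta$. From the space of polynomials of degree at most $e$ over $\Kb$, remove those with no term in $y^e$, those whose part of degree $e$ vanishes at a point at infinity of $F$, and those that vanish at a point of $F$ above $X$. This removes finitely many hyperplanes. Remove also those that vanish at two points of $F$ with the same abscissa, or to order at least two at a point of $F$ not above $X$. They lie in families, of dimension at most one, of subspaces of codimension two, hence in a proper closed subset. So some polynomial remains, and it meets $F$ in $ne$ points with distinct abscissae outside $X$. Choose $g_1$ in this way, add these abscissae to $X$, and choose $g_2$ likewise.

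Now regard the coefficients of $g_1,g_2$ as unknowns, and give $g$ the formal degree $E$ in $y$ and $R$ the formal degree $nE$. Consider the product of their two leading coefficients and of $\Res_x(R,x\Delta R')$. It is nonzero at the pair just constructed, and every pair where it is nonzero is admissible. The coefficients of $R$ have degree at most $2n$ in the unknowns, so this product has degree $O(n(n^2+nE))=O(d^3)$. The Schwartz--Zippel lemma and $q\geq d^6$ give the result.
\end{proof}

\subsection{Number of closed points}

We sort closed points by degree, as in Poonen's sieve \cite{Poo04}. A closed point of degree $k\leq e+1$ lies on $g_j$ with probability exactly $q^{-k}$, but we need to reach degrees of order $e^2$. We use the classical principle that points failing to impose independent conditions lie on a curve of low degree (compare \cite{EP90}).

\begin{lemma}\label{lem:closed}
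Assume that $F$ has no small factor. For $j=1,2$, let $r_j$ be the number of closed points of $\{F,g_j\}$ if $g_j\neq0$, and $r_j=0$ otherwise. The expectation of $r_j$ is $O((d/e)\log d)=O(d^{2/3})$.
\end{lemma}

\begin{proof}
Let $\kappa=e^2/32$. A nonzero $g_j$ is coprime to $F$, so $\{F,g_j\}$ has at most $de/\kappa=32d/e$ closed points of degree larger than $\kappa$.

Let $\mm$ be a closed point of $F$ of degree $k\leq\kappa$. Let $h(\mm)\leq k$ be the dimension of the image in $\K[x,y]/\mm$ of the polynomials of degree at most $e$. Then $g_j\in\mm$ with probability $q^{-h(\mm)}$. We sum these probabilities in two groups.

\emph{Closed points with $h(\mm)=k$.} Let $c_k$ be the number of absolutely irreducible components of $F$ that are defined over $\F_{q^k}$. An $\F_{q^k}$-point on any other component also lies on a conjugate of that component, and at most $d^2/2$ points lie on two components. By Lemma~\ref{lem:weil}, $F$ thus has at most $c_kq^k+3d^2q^{k/2}$ points over $\F_{q^k}$. Each closed point of degree $k$ accounts for $k$ of them, so this group contributes at most
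\[\sum_{k\leq\kappa}\frac{c_k}{k}+3d^2\sum_{k\geq1}q^{-k/2}.\]
The second term is $O(1)$ by \eqref{eq:param}. An irreducible factor of $F$ with $l$ components over $\Kb$ adds $l$ to $c_k$ if $l$ divides $k$, and nothing otherwise. It therefore adds at most $1+\ln\kappa$ to the first term. As there are fewer than $d/e$ factors, the contribution is $O((d/e)\log d)$.

\emph{Closed points with $h(\mm)<k$.} Let $S$ be a nonzero element of $\mm$ of least degree $s$. It is irreducible because $\mm$ is prime. The polynomials of degree less than $s$ inject into $\K[x,y]/\mm$, so $s(s+1)/2\leq k$ and $s\leq e/4$. Let $t$ be the least degree of an element of $\mm$ that is not a multiple of $S$. Since $h(\mm)<k$, Lemma~\ref{lem:ci}(ii) forces $s+t-2>e$. Hence all elements of $\mm$ of degree at most $e-s$ are multiples of $S$, and
\[h(\mm)\geq\binom{e-s+2}{2}-\binom{e-2s+2}{2}\geq s(e-2s+2).\]
There are at most $q^{\binom{s+2}{2}}\leq q^{s(s+2)}$ choices for $S$. Each is coprime to $F$, which has no small factor, and so passes through at most $sd$ closed points of $F$. This group contributes at most
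\[\sum_{1\leq s\leq e/4}sd\,q^{-s(e-3s)}\leq e^2d/q\leq1.\qedhere\]
\end{proof}

Algorithm~\ref{alg:system} draws the pair, finds the closed points of $Z$, and computes a parameterization $y=\phi(x)$ of the curve near $Z$.

\begin{algorithm}[ht]
\caption{Parameterization along $\{F,g\}$}\label{alg:system}
\begin{algorithmic}[1]
\REQUIRE $F$ normalized of degree $n\leq d$
\ENSURE Failure, or an admissible pair, the factors $R_1,\dots,R_r$ of $R$ with $r\leq B$, and $\phi\in\K[x]$ that agrees with $\phi_P$ modulo $(x-\alpha)^{T+1}$ at every $P=(\alpha,\beta)$ in $Z$
\STATE Draw $g_1,g_2$ and set $g=g_1g_2$. Fail if $\deg_yg<E$
\STATE Compute the remainder $F^*$ of $F$ by $g$ with respect to $y$, and $R=\Res_y(g,F^*)$\label{l:res}
\STATE Fail unless $R$ is squarefree of degree $nE$. Make $R$ monic\label{l:sqf}
\STATE Compute the first subresultant $s_1y+s_0$ of $g$ and $F^*$, and $v=-s_0/s_1\bmod R$\label{l:sres}
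\STATE Fail unless $xF_y(x,v)$ is invertible modulo $R$\label{l:unit}
\STATE Factor $R=R_1\cdots R_r$. Fail if $r>B$\label{l:factor}
\STATE Lift $v$ by Newton iteration to $\phi$ such that $F(x,\phi)\equiv0\bmod R^{T+1}$\label{l:newton}
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:system}
Algorithm~\ref{alg:system} is correct and costs $\aO(\mathcal C)$. If $F$ has no small factor, it fails with probability $O(1/\log d)$.
\end{proposition}

\begin{proof}
The leading coefficient of $g$ in $y$ is constant, so Line~\ref{l:res} computes $\Res_y(F,g)$ up to a nonzero constant. If Line~\ref{l:sqf} is passed, there is exactly one solution above each root $\alpha$ of $R$, and it is simple. The gcd of $g(\alpha,y)$ and $F^*(\alpha,y)$ then has degree one. By the specialization property of subresultants (recalled in \cite[\S3]{BLMPR14}), it equals $s_1(\alpha)y+s_0(\alpha)$ up to a nonzero constant. Hence $v$ is well defined and $Z=\{(\alpha,v(\alpha)):R(\alpha)=0\}$. It follows that Line~\ref{l:unit} is passed exactly by the admissible pairs, and that Newton iteration applies. The failure probability follows from Lemmas~\ref{lem:adm} and~\ref{lem:closed} and Markov's inequality, since $r=r_1+r_2$.

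As for the cost, $F^*$ has degree at most $d$ and is computed over $\K[x]/(x^{d+1})$ with $\sO(d^2)$ operations. The resultant and the subresultant take $\sO(dE^2)=\sO(d^{5/3})$ operations. As $\deg R=\sO(d^{4/3})$, Line~\ref{l:factor} costs $\aO(\mathcal C)$. Lines~\ref{l:unit} and~\ref{l:newton} perform $O(\log d)$ inversions and evaluations of $F$ and $F_y$, modulo polynomials of degree at most $nE(T+1)=\sO(d^2)$. By Lemma~\ref{lem:ku}(i), they cost $\aO(d^2\log q)$.
\end{proof}

\section{The case of large factors}\label{sec:large}

Let $(g_1,g_2)$ be admissible. We now work with the system $\{F,g^T\}$, whose equations have degrees $n$ and $m$. Let $\A=\K[x,y]/(F,g^T)$, and let $\A_j$ be the image of the polynomials of degree at most $j$.

Since $\ord_Pg=1$ on $Z$, we have $g(x,\phi)\equiv Rw\bmod R^{T+1}$ for some $w$ invertible modulo $R^T$. The substitution $y\mapsto\phi$ thus maps $\A$ onto $\K[x]/(R^T)$. Both algebras have dimension $nm$, and we identify them. The elements $x$ and $F_y$ are units of $\A$.

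Let $\chi_i\in\A$ be the idempotent equal to $1$ modulo $R_i^T$ and to $0$ modulo the other $R_j^T$. For $\mu\in\K^r$, put $\chi_\mu=\sum_i\mu_i\chi_i$, and write $\mu_P=\mu_i$ when $P\in Z$ lies above a root of $R_i$. The \emph{indicator} of an irreducible factor $G$ of $F$ is the vector $\mu\in\{0,1\}^r$ such that $\mu_P=1$ exactly when $P$ lies on $G$. The indicators have nonempty disjoint supports, which cover all indices. By the product rule, the indicator of $G$ satisfies
\begin{equation}\label{eq:logder}
\chi_\mu F_y=G_y\cdot(F/G)\quad\text{in }\A.
\end{equation}
Indeed, $G(x,\phi_P)=0$ if $P$ lies on $G$, and $(F/G)(x,\phi_P)=0$ otherwise. So $\chi_\mu F_y\in\A_{n-1}$. This is the logarithmic derivative condition of \cite{BHKS09,BLSSW04,Lec06}, with $g^T$ in place of a power of $x$.

\subsection{Residues}

Conditions on the degree can be expressed by residues, as Weimann \cite{Wei10} does along the boundary of a toric surface. Define a linear form on $\A$ by
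\[\Lambda(u)=\big\langle (uw^{-T}\bmod R^T)/R^T\big\rangle .\]
It is the sum over $P\in Z$ of the residues of the Laurent series $(u/g^T)(x,\phi_P)$. Part (i) of the next lemma is the classical duality of Euler--Jacobi and Cayley--Bacharach \cite{EGH96}. We include a proof, which is valid in all characteristics and also gives part (ii).

\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item[(i)] Let $u\in\A$ and $0\leq j\leq n+m-3$. Then $\Lambda$ vanishes on $u\A_j$ if and only if $uF_y\in\A_{n+m-3-j}$.
\item[(ii)] Let $b\in\K[x,y]$ have degree less than $n$, and let $0\leq l<n$. The coefficient of $y^{n-1}$ in $y^l\,b(0,y)\,g(0,y)^{-T}\bmod F(0,y)$ is $-\Lambda\big(y^lb/(xF_y)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ extract the coefficient of $y^{n-1}$ after reduction modulo $F$. For $a\in\K[x,y]$, let $\Theta_a=\ell(a/g^T)\in\K(x)$. The resultant of the homogenizations of $F$ and $g$ is a form of degree $nE$ in the ideal they generate. Hence $Ug\equiv R\bmod F$ for some $U$ of degree at most $nE-E$, and $\Theta_a=\ell(aU^T)/R^T$. So the finite poles of $\Theta_a$ are roots of $R$, and
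\begin{equation}\label{eq:deg}
\deg\Theta_a\leq\deg a-m-n+1.
\end{equation}

Let $P\in Z$ have abscissa $\alpha$, and let $\mathcal O=\Kb[[x-\alpha]]$. Write $F=(y-\phi_P)F^\#$ in $\mathcal O[y]$. Since $F_y(P)\neq0$, the algebra $\mathcal O[y]/(F)$ is the product of $\mathcal O$ and $\mathcal O[y]/(F^\#)$. In the second component $g$ is a unit, because $P$ is the only solution above $\alpha$. The idempotent of the first component is $F^\#/F_y(x,\phi_P)$, which $\ell$ maps to $1/F_y(x,\phi_P)$. Therefore $\Theta_a$ has the same polar part at $\alpha$ as $\big(a/(F_yg^T)\big)(x,\phi_P)$. In particular $\langle\Theta_a\rangle=\Lambda(a/F_y)$.

(i) The bilinear form $\Lambda(uu'/F_y)$ on $\A$ is nondegenerate, since $\langle uu'/R^T\rangle$ is nondegenerate and $w,F_y$ are units. By \eqref{eq:deg}, $\Lambda(a/F_y)=0$ when $\deg a\leq n+m-3$. Thus $\A_j$ and $\A_{n+m-3-j}$ are orthogonal. Their dimensions add up to $nm$, by Lemma~\ref{lem:ci}(iii) and the central symmetry of the rectangle in that formula. Each is therefore the orthogonal complement of the other, which is the claim.

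(ii) Take $a=y^lb$. By \eqref{eq:deg}, $\deg\Theta_a\leq l-m<0$, so $\langle\Theta_a/x\rangle=0$. The residues of $\Theta_a/x$ at the roots of $R$ add up to $\Lambda(a/(xF_y))$. The remaining residue is $\Theta_a(0)$, which is the stated coefficient.
\end{proof}

\subsection{Number of factors}

By \eqref{eq:logder} and Lemma~\ref{lem:dual}(i), an indicator satisfies $\Lambda(\chi_\mu a)=0$ for all $a\in\A_{m-2}$. Writing down one such equation for a random $a$ takes time about $d^2$, so we cannot afford $r$ independent ones. Algorithm~\ref{alg:count} uses the equations given by $a,ag,ag^2,\dots$ for a single $a$, which can be computed together. It solves them over the prime field.

\begin{algorithm}[ht]
\caption{Number of factors}\label{alg:count}
\begin{algorithmic}[1]
\REQUIRE $F$ and a successful output of Algorithm~\ref{alg:system}
\ENSURE A subspace $W$ of $\F_p^r$ containing the indicators, and its dimension $N$
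\STATE Draw a uniformly random $a\in\K[x,y]$ of degree at most $m-EB$
\STATE Compute the matrix $M$ with entries $M_{k,i}=\Lambda(\chi_i\,a\,g^k)$, for $0\leq k<B$ and $1\leq i\leq r$
\RETURN a basis of $W=\{\mu\in\F_p^r:M\mu=0\}$ and $N=\dim W$
\end{algorithmic}
\end{algorithm}

\begin{definition}\label{def:lucky}
Let $D=2EB$. A vector $\mu\in\F_p^r$ is {\bf approximable} if there are $b,c\in\K[x,y]$ of degree at most $D$ such that $c\chi_\mu=b$ in $\A$ and $\ord_Pc<B$ for all $P\in Z$. An admissible pair is {\bf lucky} if every approximable vector is a linear combination of the indicators.
\end{definition}

\begin{proposition}\label{prop:count}
Algorithm~\ref{alg:count} is correct and costs $\aO(d^2\log q)$. In particular, $F$ always has at most $N$ irreducible factors. If the pair is lucky, then the indicators form a basis of $W$ with probability at least $1-1/d$.
\end{proposition}

\begin{proof}
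We have $(M\mu)_k=\Lambda(\chi_\mu ag^k)$ and $\deg(ag^k)\leq m-E\leq m-2$. So $W$ contains the indicators, which are linearly independent.

Fix $\mu\in\F_p^r$, and suppose that the $\K$-linear map $a\mapsto M\mu\in\K^B$ is not onto. Then there is a nonzero univariate polynomial $\pi$ over $\K$, of degree less than $B$, such that $\Lambda$ vanishes on $\chi_\mu\pi(g)\A_{m-EB}$. Let $c=\pi(g)F_y$. By Lemma~\ref{lem:dual}(i), $c\chi_\mu\in\A_{n+EB-3}\subset\A_D$. Moreover $\deg c\leq D$, and $\ord_Pc$ is the valuation of $\pi$ at $0$, which is less than $B$. Hence $\mu$ is approximable.

Consequently, if $\mu$ is not approximable, $M\mu$ is uniformly distributed in $\K^B$. The probability that $W$ contains such a vector is at most $p^rq^{-B}\leq(p/q)^B\leq1/d$. This proves the last assertion.

It remains to bound the cost. As $m=\sO(d)$, Lemma~\ref{lem:ku}(i) yields $a(x,\phi)$, $g(x,\phi)$ and $w$ at cost $\aO(d^2\log q)$. We reduce them modulo all the $R_i^T$ with a remainder tree. The quotients $R/R_i$ take $\sO(B\,dE)=\sO(d^2)$ operations in total. We then have
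\[M_{k,i}=\langle a_i\,g(x,\phi)^k/R_i^T\rangle,\qquad a_i=a(x,\phi)\,(wR/R_i)^{-T}\bmod R_i^T .\]
Since $B\leq T$, Lemma~\ref{lem:ku}(ii) gives column $i$ at cost $\aO(T\deg R_i\log q)$, and $\sum_iT\deg R_i=nm=\sO(d^2)$. Finally, written over $\F_p$, the matrix has $B\log_pq$ rows and at most $B$ columns. Gaussian elimination takes $O(B^3\log_pq)$ operations in $\F_p$, that is, $\sO(d^2\log q)$ bit operations.
\end{proof}

\subsection{Lucky pairs}

An approximable vector defines a rational function $b/c$ that is constant to high order near each point of $Z$. In characteristic zero, one could conclude that it is constant on each component by counting the zeros of its derivative. In characteristic $p$, that argument does not exclude $p$-th powers. We use the independence of $g_1$ and $g_2$ instead.

\begin{proposition}\label{prop:lucky}
Assume that $F$ has no small factor. The probability that $(g_1,g_2)$ is admissible with $r\leq B$, and yet is not lucky, is at most $2/d^2$.
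\end{proposition}

\begin{proof}
Fix $g_1$. We may assume that it belongs to some admissible pair with $r\leq B$. Fix also an irreducible factor $G$ of $F$, of degree $\delta>e$. Let $Z_j$ be the set of solutions of $\{G,g_j\}$. Thus $Z_1$ has $e\delta$ points, which form at most $B$ closed points. We bound the probability, over $g_2$, that the pair is admissible and that some approximable vector is not constant on $Z_1\cup Z_2$.

\emph{The candidates left by $g_1$.} In the fraction field of $\K[x,y]/(G)$, let $\mathcal F$ be the set of elements $\rho=b/c$, with $\deg b,\deg c\leq D$ and $G\nmid c$, such that for every $P\in Z_1$ there is $\nu_P\in\F_p$ with $\ord_P(\rho-\nu_P)\geq9B$. This set does not depend on $g_2$. The value $\nu_P=\rho(P)$ is the same at conjugate points. Suppose that $b/c$ and $b'/c'$ in $\mathcal F$ have the same values on $Z_1$. Then $bc'-b'c$ has order at least $9B$ at $e\delta$ points of $G$, while its degree is at most $2D=8eB$. By B\'ezout's theorem, it is a multiple of $G$. So an element of $\mathcal F$ is determined by its values on $Z_1$, and $|\mathcal F|\leq p^B$.

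For each $\rho\in\mathcal F\setminus\F_p$, fix a representation $b/c$ as above, and let $Y_\rho$ be the set of zeros on $G$ of $c\prod_{\nu\in\F_p}(b-\nu c)$. This product is not a multiple of $G$, so $|Y_\rho|\leq(p+1)D\delta\leq2pd^3$.

Suppose now that the pair is admissible and that $\mu$ is approximable, with witnesses $b,c$. At each $P\in Z_1\cup Z_2$, the element $\rho=b/c$ satisfies $\ord_P(\rho-\mu_P)\geq T-B=9B$. Hence $\rho\in\mathcal F$, and $\rho$ takes the value $\mu_P\in\F_p$ at each such $P$. If $\mu$ is not constant on $Z_1\cup Z_2$, then $\rho\notin\F_p$ and $Z_2\subset Y_\rho$.

\emph{Their elimination by $g_2$.} Fix $\rho\in\mathcal F\setminus\F_p$. Let $h=\binom{e+2}{2}$, so that $g_2$ is uniform among $q^h$ polynomials. If the pair is admissible, $\Kb[x,y]/(G,g_2)$ is the algebra of functions on the $e\delta$ points of $Z_2$. Since $\delta>e$, Lemma~\ref{lem:ci}(iii) shows that evaluation on $Z_2$ has rank $h-1$ on the polynomials of degree at most $e$. So some $h-1$ points of $Z_2$ determine $g_2$ up to a scalar. It follows that at most $q|Y_\rho|^{h-1}$ polynomials $g_2$ give an admissible pair with $Z_2\subset Y_\rho$. As $h-1\geq B$, this event has probability at most $(2pd^3/q)^B$.

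We sum over $\rho$ and $G$. By \eqref{eq:param}, the total is at most $d\,(2p^2d^3/q)^B\leq2/d^2$. Outside these events, every approximable vector is constant on each factor, and so is a combination of the indicators.
\end{proof}

\subsection{Recovering the factors}

The indicators tell which points of $Z$ lie on which factor. Algorithm~\ref{alg:large} transfers this information to the line $x=0$ through Lemma~\ref{lem:dual}(ii). It then splits $F(0,y)$ by gcds of the kind used in \cite{Gao03}, and lifts the result. The count $N$ certifies the output.

\begin{algorithm}[ht]
\caption{Large factors}\label{alg:large}
\begin{algorithmic}[1]
\REQUIRE $F$ normalized of degree $n\leq d$
\ENSURE Failure, or the irreducible factors of $F$
\STATE Run Algorithms~\ref{alg:system} and~\ref{alg:count}, failing if the former does
\STATE Put $i,i'$ in the same class if $\mu_i=\mu_{i'}$ for all $\mu\in W$. Fail unless there are $N$ classes
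\STATE Choose distinct $\gamma_1,\dots,\gamma_N\in\K$, and define $\mu\in\K^r$ by $\mu_i=\gamma_j$ for $i$ in the $j$-th class
\STATE Compute $\theta_l=-\Lambda(\chi_\mu y^l/x)$ for $0\leq l<n$\label{l:theta}
\STATE With $f=F(0,y)$, compute the polynomial part $\beta$ of $f\sum_{l<n}\theta_ly^{-l-1}$, and $b_0=\beta\,g(0,y)^T\bmod f$
\STATE Compute $u_j=\gcd(f,b_0-\gamma_jf')$ for $1\leq j\leq N$. Fail unless they are nonconstant with product $f$
\STATE Lift the $u_j$ to factors $G_j$ of $F$ modulo $x^{n+1}$. Fail unless $\deg G_j=\deg u_j$ for all $j$
\RETURN $G_1,\dots,G_N$
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:large}
Algorithm~\ref{alg:large} is correct and costs $\aO(\mathcal C)$. If $F$ has no small factor, it fails with probability $O(1/\log d)$.
\end{proposition}

\begin{proof}
Suppose that the algorithm returns. The product of the $G_j$ has degree $n$ and agrees with $F$ modulo $x^{n+1}$, so it equals $F$. By Proposition~\ref{prop:count}, $F$ has at most $N$ irreducible factors. The $N$ nonconstant polynomials $G_j$ are therefore irreducible, whatever the random choices were.

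Assume that $F$ has no small factor. By Propositions~\ref{prop:system}, \ref{prop:count} and~\ref{prop:lucky}, with probability $1-O(1/\log d)$ the first line succeeds and the indicators form a basis of $W$. The classes then correspond to the irreducible factors $H_1,\dots,H_N$ of $F$. Let
\[b=\sum_j\gamma_j\,\frac{\partial H_j}{\partial y}\,\frac F{H_j},\]
which has degree less than $n$. By \eqref{eq:logder}, $\chi_\mu=b/F_y$ in $\A$. Let $\beta^*=b(0,y)g(0,y)^{-T}\bmod f$. By Lemma~\ref{lem:dual}(ii), $\theta_l$ is the coefficient of $y^{n-1}$ in $y^l\beta^*\bmod f$. This is also the coefficient of $y^{-l-1}$ in the expansion of $\beta^*/f$ at infinity. Hence $\beta=\beta^*$ and $b_0=b(0,y)$. At a root of $H_j(0,y)$, we have $b_0=\gamma_jf'$ and $f'\neq0$. Thus $u_j=H_j(0,y)$, the lifting gives $G_j=H_j$, and the algorithm does not fail.

The first line costs $\aO(\mathcal C)$. Line~\ref{l:theta} consists of Chinese remaindering and one application of Lemma~\ref{lem:ku}(ii), with $S=R^T$ and $u=\phi$. The other lines take $\sO(d^2)$ operations.
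\end{proof}

\section{Wrap up}\label{sec:wrap}

We now combine the algorithms and remove the assumptions on $F$ and on the field. The reductions are standard, but we check that they fit in the bound.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, there is a Las-Vegas algorithm that computes the irreducible factors, with their multiplicities, of any $F\in\F_q[x,y]$ of total degree $d\geq1$, using an expected number of $O((d^2\log q+d^{4/3}\log^2q)^{1+\varepsilon})$ bit operations.
\end{theorem}

\begin{proof}
\emph{Normalized $F$, with $q\geq p^2d^6$.} If $d\leq d_0$, we factor $F(0,y)$, lift, and try all subsets of the lifted factors. Otherwise we run Algorithm~\ref{alg:small} and divide $F$ by the factors found. If the quotient is not $1$, we run Algorithm~\ref{alg:large} on it, with the same parameters \eqref{eq:param}. In case of failure we start again. By Propositions~\ref{prop:small} and~\ref{prop:large}, a round costs $\aO(\mathcal C)$, never gives a wrong answer, and succeeds with probability at least $1/2$ if $d_0$ is large enough.

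\emph{Arbitrary $F$, with $q\geq p^2d^6$.} Draw $\alpha,\beta\in\K$ and let $\tilde F=F(x+\alpha y+\beta,y)$. This takes $O(d)$ univariate Taylor shifts, one for each power of $y$ and one for each homogeneous component. Let $F_0$ be the product of the distinct irreducible factors of $F$. It remains squarefree over $\Kb$. The lines that are tangent to $F_0$, or pass through one of its singular points or points at infinity, form a family of dimension at most one. Hence the leading coefficient and the discriminant of $F_0(\alpha y+\beta,y)$ are nonzero polynomials in $\alpha,\beta$, and their product has degree at most $2d^2$. So with probability at least $1-2d^2/q\geq1/2$ we have, after scaling,
\begin{equation}\label{eq:sqf}
\tilde F=\prod_iH_i^i,
\end{equation}
where the $H_i$ are normalized and the $H_i(0,y)$ are pairwise coprime.

In that case, the $H_i(0,y)$ are read from the factorization of $\tilde F(0,y)$, and Lemma~\ref{lem:classical}(i) gives the powers $H_i^i$. Write $i=p^ji'$ with $p\nmid i'$. We extract the $i'$-th root by Newton iteration in $1/y$ over $\K[x]/(x^{d+1})$, which takes $\sO(d^2)$ operations for all $i$ together. We extract the $p^j$-th root by dividing the exponents by $p^j$ and applying the automorphism $c\mapsto c^{1/p^j}$ to the coefficients. For each of the $O(\log d)$ values of $j$, the image of the generator $z$ of $\K$ costs $\sO(\log^2q)$ bit operations. Each coefficient then costs $\aO(\log q)$, by Lemma~\ref{lem:ku}(i) over $\F_p$.

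We check that the polynomials obtained are normalized and satisfy \eqref{eq:sqf}. If this or an earlier step breaks down, we draw $\alpha,\beta$ again. We then factor each nonconstant $H_i$ by the first case, and undo the change of variables. Since $\sum_i\deg H_i\leq d$, the total cost is $\aO(\mathcal C)$.

\emph{The case $q<p^2d^6$.} Let $\K$ be the smallest extension of $\F_q$ with at least $p^2d^6$ elements. Its degree over $\F_p$ is $O(\log2d)$. We can therefore construct $\K$, and the matrices over $\F_p$ of an embedding of $\F_q$ and of the map $c\mapsto c^q$, with an expected number of $(\log2d)^{O(1)}\sO(\log^2p)$ bit operations \cite[Ch.~14]{GG13}. We factor $F$ over $\K$ and make the factors monic for a fixed monomial order. The irreducible factors over $\F_q$ are the products of the orbits under $c\mapsto c^q$, with the same multiplicities. Sorting the factors into orbits and multiplying them takes $\sO(d^2\log|\K|)$ bit operations. As $\log|\K|=O(\log q+\log d)$, the bound is unchanged.
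\end{proof}

\section{Absolute irreducibility}\label{sec:abs}

A polynomial is absolutely irreducible if it is irreducible over the algebraic closure of its coefficient field. Over $\F_q$, it suffices to factor it and to look for a smooth rational point. Over $\Z$, we reduce modulo a random prime and use the following effective form of Noether's theorem.

\begin{lemma}[\cite{Kal95}]\label{lem:noether}
For each $d\geq2$, there are integer polynomials $\Phi_t$, of degree and bitsize $d^{O(1)}$, in the coefficients of a bivariate polynomial $F$ of degree at most $d$, with the following property. Over any field, $F$ is absolutely irreducible of degree $d$ if and only if some $\Phi_t(F)$ is nonzero.
\end{lemma}

\begin{theorem}\label{thm:abs}
Absolute irreducibility of a bivariate polynomial $F$ of total degree $d\geq2$ can be tested at cost $\aO(d^2\log^2q)$ over $\F_q$, and at cost $\aO(d^2\tau)$ for integer coefficients of bitsize at most $\tau$. The test accepts an absolutely irreducible polynomial with probability at least $1/2$, and it never accepts any other polynomial.
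\end{theorem}

\begin{proof}
Over $\F_q$, we may assume as above that $q\geq p^2d^6\geq4d^6$. We run the algorithm of Theorem~\ref{thm:main} and reject if $F$ is reducible. Otherwise that algorithm has found coordinates in which $F$ is normalized. We draw $4d$ elements $\xi\in\F_q$, and accept if some $F(\xi,y)$ is squarefree and has a root in $\F_q$. By multipoint evaluation and gcds with $y^q-y$, this takes $\sO(d^2\log q)$ field operations.

If the test accepts, $F$ has a smooth $\F_q$-point. The unique component through this point is defined over $\F_q$, so it is $F$ itself. Conversely, let $F$ be absolutely irreducible. By Lemma~\ref{lem:weil}, it has at least $q-d^2\sqrt q-d-d^3\geq q/2$ affine $\F_q$-points whose abscissa is not a root of its discriminant in $y$. Each $\xi$ thus succeeds with probability at least $1/(2d)$, and the test accepts with probability at least $3/4$.

Over $\Z$, we draw a random prime $p\leq(d\tau)^c$, for a large enough absolute constant $c$. We reject if the degree of $F$ drops modulo $p$, and otherwise we test $F\bmod p$. The reduction takes $\sO(d^2\tau)$ bit operations and the test costs $\aO(d^2\log^2(d\tau))$. By Lemma~\ref{lem:noether}, acceptance implies that $F$ is absolutely irreducible. Conversely, if $F$ is absolutely irreducible, some $\Phi_t(F)$ is a nonzero integer of bitsize $d^{O(1)}\tau$. For $c$ large enough, $p$ divides it with probability at most $1/4$.
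\end{proof}

\section{Conclusion}

We have shown that a dense bivariate polynomial of total degree $d$ over a fixed finite field can be factored in expected time $O(d^{2+\varepsilon})$, for every input. The gain comes from the choice of the auxiliary curve. A multiple random curve of degree about $d^{1/3}$ carries as much information as a multiple line, but it meets the input curve in only about $d^{2/3}$ closed points.

Several questions are not answered here. Our bound is in terms of the total degree, and we do not claim a cost almost linear in $d_xd_y$ for very unbalanced partial degrees $d_x,d_y$. The method depends on the Frobenius map and on bit-complexity algorithms for modular composition, so it gives no bound in the algebraic model over an abstract field. Over $\Z$, it decides absolute irreducibility but does not compute the factors.

Finally, the result is asymptotic. The threshold $d_0$ implied by \eqref{eq:param} is very large, and the algorithms of Lemma~\ref{lem:ku} are not known to be competitive in practice.

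\end{document}
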